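# Tracy–Widom fluctuations and the directed landscape for undirected first-passage percolation near the percolation cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study undirected first-passage percolation on $\mathbb Z^2$ with a fixed i.i.d. weight law whose smallest value has probability above the oriented percolation threshold. We assume a condition on the next smallest value that holds for integer weights and for the chemical distance. For endpoints at distance $n$ lying a distance $d$ outside the percolation cone, with $n^{1/2}\ll d\le n^{5/7-\varepsilon}$, the passage time has GUE Tracy–Widom fluctuations. If also $d\ge n^{1/2+\varepsilon}$, the rescaled metric converges to the directed landscape. We also find the exact one-sided curvature of the limit shape at the end of its flat edge.

## 1. Introduction

### 1.1 The model

Identify $\mathbb Z^2$ with $\Lambda=\{(z,t)\in\mathbb Z^2: z+t\text{ even}\}$, with edges joining $(z,t)$ to $(z\pm1,t+1)$. We call $t$ the *level*. *Layer* $t$ is the set of edges between levels $t$ and $t+1$. Intervals on a level contain only sites of $\Lambda$.

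The edges carry i.i.d. weights $\tau\in[1,\infty]$. An edge is *open* if $\tau=1$. Throughout,
$$\vec p_c<p:=\mathbb P(\tau=1)<1,$$
where $\vec p_c$ is the threshold for oriented bond percolation. Let $T(x,y)$ be the infimum of the weights of all lattice paths from $x$ to $y$. Paths may move in any direction.

To avoid moment assumptions, put $\tilde T(x,y)=T(\tilde x,\tilde y)$. Here $\tilde x$ is the site of the infinite unoriented open cluster nearest to $x$, with ties broken by a translation-invariant rule. The time constant is the norm given on lattice points by
$$\mu(x)=\lim_m \mathbb E\tilde T(0,mx)/m=\inf_m \mathbb E\tilde T(0,mx)/m$$
(see [CT]).

Let $r(t)$ be the rightmost site of level $t$ reached from $(-\infty,0]\times\{0\}$ by an upward open path. There are $\alpha\in(0,1)$ and $\sigma>0$ such that $(r(t)-\alpha t)/\sqrt t\Rightarrow N(0,\sigma^2)$ [D, GP, K]. The cone $|z|\le\alpha t$ is the *percolation cone*. On it $\mu(z,t)=t$, so the limit shape has a flat edge [DL, M].

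Define
$$\kappa=\min\{2,\ \operatorname{ess\,inf}(\tau-1\mid\tau>1)\}.$$
The fluctuation results use the following condition.

**(A)** Either $\kappa=2$, or $\kappa>0$ and $\mathbb P(\tau=1+\kappa)>0$.

It holds for all integer-valued laws and all finitely supported laws. It also holds for the chemical distance, where $\tau\in\{1,\infty\}$ and $\kappa=2$.

### 1.2 Results

Fix $\varepsilon>0$, and let $\chi$ have the GUE Tracy–Widom law.

**Theorem 1.** Assume (A). Let $x_n=(\alpha n+d_n,n)\in\Lambda$ with $d_n>0$, and put $k=d_n^2/(4\sigma^2n)$. If $k\to\infty$ and $k\le n^{3/7-\varepsilon}$, then
$$\frac{n+\kappa k-\tilde T(0,x_n)}{\kappa k^{1/3}}\Rightarrow\chi .$$
If also $k\ge n^\varepsilon$, all moments converge. In particular,
$$\operatorname{Var}\tilde T(0,x_n)\sim\kappa^2k^{2/3}\operatorname{Var}\chi .$$
If $\tau<\infty$ a.s., the convergence in law also holds for $T$.

Let $\mathcal L$ be the directed landscape [DOV].

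**Theorem 2.** Assume (A), and let $k=k_n$ be integers with $n^\varepsilon\le k\le n^{3/7-\varepsilon}$. Put
$$m(y,t)=n(t+2yk^{-1/3}),\qquad \Pi(y,t)=\Big(\alpha\, m(y,t)+2\sigma\sqrt{nk}\,(t+yk^{-1/3}),\ m(y,t)\Big),$$
with $\Pi$ rounded to $\Lambda$. Then
$$\mathcal L_n(x,s;y,t):=\frac{m(y,t)-m(x,s)+\kappa k(t-s)-\tilde T(\Pi(x,s),\Pi(y,t))}{\kappa k^{1/3}}$$
converges in law to $\mathcal L$, uniformly on compact subsets of $\{s<t\}$.

**Theorem 3.** Without assuming (A), as $s\downarrow0$,
$$\mu(\alpha+s,1)=1+\frac{\kappa}{4\sigma^2}\,s^2+o(s^2).$$
Under (A), the error is $O(s^3\log^{34}(1/s))$.

In Theorems 1 and 2 the weight law is fixed and the direction tends to the edge of the cone. The KPZ conjecture in a fixed direction outside the cone remains open.

### 1.3 Previous results

*Directed models.* Bodineau–Martin [BM] and Baik–Suidan [BS] proved Tracy–Widom universality for last-passage percolation near an axis. The exponent $3/7$ comes from [BM]. McKeown–Zhang [MZ] obtained the directed landscape in that regime. Groisman, Ramírez, Saglietti and Zaninovich [GRSZ] transferred these results to random walk in random environment. For the solvable random walk web distance and its Brownian limit, KPZ limits are due to Vető–Virág [VV] and Dauvergne–Zhang [DZ].

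*Fluctuations of undirected models.* To my knowledge, no Tracy–Widom or landscape limit was known for undirected first-passage percolation on $\mathbb Z^2$ with a fixed i.i.d. law, along any sequence of endpoints.

In fixed directions outside the cone, the general lower bound on the variance is $c\log n$, and $cn^{1/4}$ is known in some unspecified direction [NP, AD]. The general upper bound is $Cn/\log n$, going back to [BKS]. Upper bounds $n^{1-c}$ are known for rotationally invariant models [BSS, AB], and on the lattice under an unverified regularity hypothesis on $\mu$ (see [AB]). Along the endpoints it covers, Theorem 1 gives exact variance asymptotics, of order up to $n^{2/7-\varepsilon}$.

*The edge of the cone.* Marchand [M] showed that $\mu(\alpha+s,1)>1$. Auffinger–Damron [AD] showed that $\mu(\alpha+s,1)=1+o(s)$. Zhang [Z] states a lower bound amounting to $1+s^{2+o(1)}$. Basdevant–Enriquez–Gerin–Gouéré [BEGG] found a parabolic shape for the chemical distance in the limit $p\to1$. Theorem 3 gives the exact coefficient at every fixed $p$.

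Sarkar–Sun [SS] showed that rightmost open paths converge to the Brownian web. Ransford–Vető–Virág [RVV, Conjecture 10.3] conjecture a limit for directed Bernoulli passage times in the window $d=O(\sqrt n)$. Our theorems concern the KPZ regime beyond that window, and we do not prove their conjecture.

### 1.4 Method

We use the comparison principle of [GRSZ] and [BM]. If the relevant paths have only $k$ exceptional steps, one compares with last-passage percolation at a cost of $n^{o(1)}$ per exceptional step. The total cost is below the fluctuation scale $n^{1/2}k^{-1/6}$ when $k\le n^{3/7-\varepsilon}$.

Here the edge of the cone plays the role of the axis, and the exceptional steps are those that go down or use a closed edge. The difficulty is that there are no independent rows to compare with. We construct them from the boundaries of the regions reachable with $0,1,2,\dots$ exceptional steps. Neighbouring boundaries share randomness when they are close. We show that the resulting errors do not accumulate, because the push that each boundary gives the next one absorbs them.

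## 2. Tools

Put $\ell=\lceil\log^2n\rceil$. An event holds *with overwhelming probability* (w.o.p.) if it fails with probability $O(n^{-D})$ for every $D$, uniformly in any indices involved. We may intersect polynomially many such events. The constants $c,C$ do not depend on $n$ or on these indices.

The Cauchy–Schwarz and Markov inequalities give:

**(T)** If $\mathbb EX^2\le n^C$ and $|X|\le b$ w.o.p., then for any $\sigma$-field $\mathcal G$, w.o.p. $\mathbb E[|X|1_{|X|>b}\mid\mathcal G]\le1/2$.

### Oriented percolation

The *descendants* of a site are the sites reached from it by upward open paths. A site *percolates* if it has infinitely many descendants. For a subset $A$ of a level, $\Phi A$ is its set of descendants on the next level. Put $H_u(A)=\mathbb E\max\Phi^uA$.

Let $\mathcal F_t$ be generated by the weights in layers $0,\dots,t-1$, together with independent auxiliary variables attached to those times.

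**(P1)** [D, §§10, 12] A site percolates with positive probability. The probability that its descendants survive $m$ steps and later die out is at most $Ce^{-cm}$. So is the probability that none of $m$ given sites of a level percolates.

**(P2)** If a site $y$ has descendants on some level, the rightmost of them is also the rightmost descendant of $(-\infty,y]$ on that level.

This holds because upward paths that change order must meet.

**(P3)** Let $X(t)$ be an $\mathcal F_t$-measurable site of level $t$. The probability that none of $X(s),\dots,X(s+m)$ percolates is at most $Ce^{-cm}$.

To see this, follow the descendants of $X(s)$. If they die out at time $s_1$, follow those of $X(s_1)$, and so on. Each trial uses fresh layers. By (P1), the number of failures is geometric and their durations have exponential tails.

**(P4)** One can couple $r$ with a standard Brownian motion $B$ so that w.o.p.
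$$\max_{t\le n}|r(t)-\alpha t-\sigma B(t)|\le C\ell .$$

Indeed, by Kuczek [K], the times at which $(r(t),t)$ percolates cut $r$ into an initial piece and an independent sequence of i.i.d. cycles. Their durations have exponential tails by (P3). By (P2), the displacement within a cycle is at most its duration.

Bashtova–Shashkin [BaS, Theorem 1] treat processes with i.i.d. cycles whose durations and maximal displacements have exponential moments. They give a Brownian coupling whose error on $[0,n]$ exceeds $C\log n+x$ with probability at most $Ce^{-cx}$. The initial piece contributes $O(\ell)$ w.o.p., by (P1) and (P3).

**(P5)** (Durrett [D].) If $H_u(A)$ is finite and $y\ge\max A+2$, then $H_u(A\cup\{y\})\ge H_u(A)+2$.

The difference equals $\mathbb E(\max\Phi^u\{y\}-\max\Phi^uA)^+$. This can only decrease when $A$ is enlarged to $(-\infty,y-2]$, and then it equals $2$ by translation invariance.

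### Brownian last passage

For independent standard Brownian motions $B_0,B_1,\dots$, let
$$\mathcal B_j(t)=\max_{0=t_0\le\dots\le t_{j+1}=t}\ \sum_{i=0}^j\big(B_i(t_{i+1})-B_i(t_i)\big).$$
The variable $\mathcal B_{m-1}(t)/\sqrt t$ has the law of the top eigenvalue $\lambda_m$ of an $m\times m$ GUE matrix [Ba]. We have $m^{1/6}(\lambda_m-2\sqrt m)\Rightarrow\chi$ [TW], and by [LR],
$$\mathbb P\big(m^{1/6}|\lambda_m-2\sqrt m|>y\big)\le Ce^{-cy}\qquad(0\le y\le m^{2/3}).\tag{1}$$
By [DOV, Theorem 1.5], in a suitable coupling and locally uniformly in $(y,t)\in\mathbb R\times(0,\infty)$,
$$\mathcal B_{\lfloor kt\rfloor}(t+2yk^{-1/3})=2t\sqrt k+2yk^{1/6}+k^{-1/6}\big(\mathcal L(0,0;y,t)+o(1)\big).\tag{2}$$

## 3. The coupling theorem

A *defect system* is a family $(\xi_j(t))_{j,t\ge0}$, where $\xi_j(t)$ is a subset of level $t$ determined by the weights in layers $0,\dots,t-1$. Writing $R_j(t)=\max\xi_j(t)$, we require the following.

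**(S1)** $\xi_j(0)=(-\infty,R_j(0)]$, with $R_0(0)=0$ and $R_j(0)-R_{j-1}(0)\in\{0,2\}$. Also $\xi_0(t+1)=\Phi\xi_0(t)$.

**(S2)** For $j\ge1$, we have $\xi_{j-1}(t)\subset\xi_j(t)$ and
$$\Phi\xi_j(t)\subset\xi_j(t+1)\subset\Phi\xi_j(t)\cup(-\infty,R_{j-1}(t)+3].$$

**(S3)** There is $c_0>0$ such that, on $\{R_j(t)=R_{j-1}(t)\}$,
$$\mathbb P\big(R_j(t+1)>\max\Phi\xi_j(t)\mid\mathcal F_t\big)\ge c_0.$$

**Theorem 4.** For each $n$, any defect system can be coupled with independent Brownian motions so that w.o.p.
$$|R_j(t)-\alpha t-\sigma\mathcal B_j(t)|\le C(j+1)\ell^{17}\qquad\text{for all }0\le j,t\le n.$$

The proof occupies the rest of this section. Put $N=2n$. We consider $j\le n$ and times at most $N$. Note that
$$r(t)\le R_j(t)\le2j+3t,\qquad R_j(t+1)\le R_j(t)+3.$$
By these bounds and (P1), every moment of each variable below is polynomially bounded, so (T) applies.

### Step 1. Replacing right edges by submartingales

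W.o.p.,
$$\xi_j(t)\text{ contains a percolating site in }[R_j(t)-6\ell,R_j(t)].\tag{3}$$
For $t\ge\ell$, (P3) gives $u\in[t-\ell,t]$ such that $(R_j(u),u)$ percolates. An infinite open path from this site meets level $t$ at a position at least $R_j(u)-\ell\ge R_j(t)-4\ell$. For $t<\ell$, argue in the same way from a percolating site among the $\ell$ rightmost sites of $\xi_j(0)$.

It follows that w.o.p.
$$|R_j(t+1)-R_j(t)|\le7\ell.\tag{4}$$

Define
$$e_t=\mathbb E\,r(N-t),\qquad M_j(t)=H_{N-t}(\xi_j(t)),\qquad M_j'(t)=H_{N-t-1}(\Phi\xi_j(t)).$$
Write $M_j(t+1)-M_j(t)=\nu_j(t)+g_j(t)$, where
$$\nu_j(t)=M'_j(t)-M_j(t),\qquad g_j(t)=M_j(t+1)-M'_j(t).$$
Then $\mathbb E[\nu_j(t)\mid\mathcal F_t]=0$. By (S2), $g_j(t)\ge0$ and $M_j\ge M_{j-1}$.

**Lemma 5.** W.o.p., $|M_j(t)-R_j(t)-e_t|\le C\ell$ and $|\nu_j(t)|\le C\ell$.

*Proof.* Monotonicity gives $M_j(t)\le R_j(t)+e_t$.

Let $Z$ and $Z'$ be the rightmost descendants on level $N$ of the level-$t$ sets $\xi_j(t)$ and $(-\infty,R_j(t)-6\ell]$. By (3) and (P2), $Z\ge Z'$ w.o.p. Applying (T) to $(Z'-Z)^+$ gives, w.o.p.,
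$$M_j(t)\ge R_j(t)-6\ell+e_t-1.$$

The set $\Phi\xi_j(t)$ has maximum at most $R_j(t)+1$, and w.o.p. contains a percolating site at least $R_j(t)-6\ell-1$. The same argument therefore gives $|M'_j(t)-R_j(t)-e_{t+1}|\le C\ell$. Finally, $|e_{t+1}-e_t|\le C\ell$ by (4) for $j=0$ and (T). ∎

### Step 2. Independent driving processes

Say that $j$ is *in contact* at time $t$ if $j\ge1$ and $R_j(t)-R_{j-1}(t)\le4\ell$. Otherwise $j$ is *isolated*. Every $j\ge1$ is in contact at time $0$.

We couple processes as seen from their right edges, an idea from [GP]. For each $j$ and $t$, define a configuration $\omega_j(t)$ of open and closed upward edges at relative positions $y=0,-2,-4,\dots$ as follows.

* If $j$ is isolated at time $t$ and $y\ge-4\ell$, copy the states of the two upward edges at $(R_j(t)+y,t)$.
* Otherwise use fresh auxiliary Bernoulli($p$) variables.

The copied windows are $\mathcal F_t$-measurable. They are also disjoint: if $j<j'$ and $j'$ is isolated, then $R_{j'}(t)-4\ell>R_{j'-1}(t)\ge R_j(t)$. So, given $\mathcal F_t$, the entries of $(\omega_j(t))_j$ are i.i.d. Bernoulli($p$). They are $\mathcal F_{t+1}$-measurable, and hence the whole array is i.i.d.

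Let $\eta_j(0)=(-\infty,0]$ and $S_j(t)=\max\eta_j(t)$. Obtain $\eta_j(t+1)$ from $\eta_j(t)$ by one step of oriented percolation, using $\omega_j(t)$ with relative position $0$ placed at $S_j(t)$.

The $\eta_j$ are then independent copies of $\xi_0$, so the $S_j$ are independent copies of $r$. Moreover, $H_{N-t}(\eta_j(t))$ is an $(\mathcal F_t)$-martingale. By equality in law, (4) and Lemma 5 apply to $\eta_j$.

Put $U_j=R_j-S_j$.

**Lemma 6.** W.o.p., whenever $\ell\le t<N$ and $j$ is isolated throughout $[t-\ell,t]$, we have $U_j(t+1)=U_j(t)$.

*Proof.* By (P3), w.o.p. there is $u\in[t-\ell,t]$ such that $(x,u):=(R_j(u),u)$ percolates. For $u\le v\le t+1$, let $D(v)$ be its set of descendants on level $v$. This set is nonempty and lies within distance $v-u$ of $x$.

We first claim that $R_j(v)=\max D(v)$. By (P2), only sites added through (S2) after time $u$ could spoil this. While $j$ is isolated, $R_j$ increases by at most one per step. So a site added at time $v+1$, where $u\le v\le t$, lies to the left of $x+(v-u)-4\ell+3$. Up to level $t+1$, its descendants lie to the left of $x-3\ell+3$, and hence to the left of the sets $D$. This proves the claim.

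For $v\le t$, the set $D(v)$ therefore lies in the copied window $[R_j(v)-4\ell,R_j(v)]$.

Now we show by induction on $v$ that the descendants of $(S_j(u),u)$ in $\eta_j$ form the set $D(v)-U_j(u)$. If this holds at level $v$, then (P2) gives $S_j(v)=R_j(v)-U_j(u)$. For $v\le t$ the two sets then use the same edge variables in the next step, which completes the induction. Thus $U_j$ is constant on $[u,t+1]$. ∎

### Step 3. Each contact produces a push

Put $w=\ell^7$.

**Lemma 7.** W.o.p., whenever $j$ is in contact at a time $s\le n$,
$$\mathbb E[G\mid\mathcal F_s]\ge1,\qquad\text{where }G=\sum_{t=s}^{s+w-1}g_j(t).$$

*Proof.* Let $q(t)=\nu_j(t)-\nu_{j-1}(t)$. We first show that at every time $t<N$,
$$\mathbb E[q(t)^2+g_j(t)\mid\mathcal F_t]\ge c.\tag{5}$$

If $R_j(t)=R_{j-1}(t)$, then (S3) and (P5) give $g_j(t)\ge2$ with conditional probability at least $c_0$.

If $R_j(t)>R_{j-1}(t)$, consider the edge from $(R_j(t),t)$ to $(R_j(t)+1,t+1)$. Its state does not affect $M'_{j-1}(t)$. By (P5), opening it raises $M'_j(t)$ by at least $2$, whatever the other edges are. So $q(t)$ has conditional variance at least $4p(1-p)$. This proves (5).

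Write $\mathbb E_s=\mathbb E[\,\cdot\mid\mathcal F_s]$ and $Q=\sum_{t=s}^{s+w-1}q(t)$. Suppose that $\mathbb E_sG<1$. Then (5) gives $\mathbb E_sQ^2\ge cw-1$. Burkholder's inequality, Lemma 5 and (T) give, w.o.p.,
$$\mathbb E_sQ^4\le Cw\sum_{t=s}^{s+w-1}\mathbb E_s\,q(t)^4\le Cw^2\ell^4 .$$
Since $\mathbb E_sQ=0$, Hölder's inequality yields
$$\mathbb E_sQ^-=\tfrac12\mathbb E_s|Q|\ge\frac{(\mathbb E_sQ^2)^{3/2}}{2(\mathbb E_sQ^4)^{1/2}}\ge\frac{c\sqrt w}{\ell^2}=c\,\ell^{3/2}.$$

Let $\Delta=M_j-M_{j-1}\ge0$. Because $g_{j-1}\ge0$,
$$0\le\Delta(s+w)\le\Delta(s)+Q+G.$$
Together with $G\ge0$, this gives $G\ge Q^--\Delta(s)$. At a contact time, $\Delta(s)\le C\ell$ w.o.p. by Lemma 5. Hence $\mathbb E_sG\ge c\ell^{3/2}-C\ell>1$ for large $n$, a contradiction. ∎

### Step 4. The pushes absorb the errors

**Lemma 8.** W.o.p., $U_j(t)-U_j(s)\ge-C\ell^{17}$ for all $1\le j\le n$ and $0\le s\le t\le n$.

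*Proof.* Fix $j$ and let $V(t)=M_j(t)-H_{N-t}(\eta_j(t))$. Then $V(t)-\sum_{u<t}g_j(u)$ is a martingale. By Lemma 5, $|V-U_j|\le C\ell$ w.o.p.

Let $\rho_0=0$. If $\rho_i\le n$, let $\rho_{i+1}$ be the first contact time of $j$ in $[\rho_i+w,N]$, or $N$ if there is none, and put
$$\zeta_i=V(\rho_{i+1})-V(\rho_i).$$
If $\rho_i>n$, put $\rho_{i+1}=\rho_i$ and $\zeta_i=1$. The $\rho_i$ are stopping times, and $\rho_{n+1}>n$.

There is no contact in $[\rho_i+w,\rho_{i+1})$. By Lemma 6, $U_j$ changes in at most $w+\ell$ steps of $[\rho_i,\rho_{i+1}]$. So by (4), w.o.p.,
$$\text{both }|\zeta_i|\text{ and the oscillation of }U_j\text{ on }[\rho_i,\rho_{i+1}]\text{ are at most }b:=C\ell^8.\tag{6}$$

Each $\rho_i\le n$ is a contact time. Optional stopping, Lemma 7 and $g_j\ge0$ therefore give $\mathbb E[\zeta_i\mid\mathcal F_{\rho_i}]\ge1$ w.o.p.

Put $\zeta_i'=\zeta_i1_{|\zeta_i|\le b}$. By (6) and (T), w.o.p. we have $\zeta_i'=\zeta_i$ and $\mathbb E[\zeta'_i\mid\mathcal F_{\rho_i}]\ge1/2$ for all $i\le n$.

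Apply Azuma's inequality to the martingale differences $\zeta'_i-\mathbb E[\zeta'_i\mid\mathcal F_{\rho_i}]$, which are bounded by $2b$. It shows that w.o.p. every sum of $m$ consecutive terms among $\zeta_0,\dots,\zeta_n$ is at least
$$m/2-2b\sqrt{m\ell}\ \ge\ -2b^2\ell .$$
So $V$, and hence $U_j$, decreases by at most $C\ell^{17}$ between any two of the times $\rho_i$. The oscillation bound in (6) extends this to all $s\le t\le n$. ∎

### Step 5. Proof of Theorem 4

Let $j\ge1$ and $t\le n$, and work on the events above. For every $s\le t$, Lemma 8 and $R_j(s)\ge R_{j-1}(s)$ give
$$R_j(t)\ge R_{j-1}(s)+S_j(t)-S_j(s)-C\ell^{17}.$$

Conversely, let $s$ be the last contact time in $[0,t]$. Then $R_j(s)\le R_{j-1}(s)+4\ell$. Also $|U_j(t)-U_j(s)|\le C\ell^2$ by Lemma 6 and (4). Hence
$$R_j(t)=\max_{0\le s\le t}\big[R_{j-1}(s)+S_j(t)-S_j(s)\big]+O(\ell^{17}).\tag{7}$$
The index $0$ is always isolated, so $R_0=S_0+O(\ell^2)$.

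Apply (P4) independently to each $S_j$, obtaining independent Brownian motions $B_j$. Iterating (7) gives the theorem with the times $t_i$ in the definition of $\mathcal B_j$ restricted to integers. W.o.p. each $B_i$ oscillates by at most $\ell$ on every unit interval of $[0,n]$. Removing the restriction therefore costs $O((j+1)\ell)$. ∎

## 4. Comparison with the passage time

The *excess* of a step is its weight minus its change of level. An upward open step has excess $0$. We call every other step a *defect*. A defect has excess at least $\kappa$, since a downward step has excess at least $2$.

### The outer system

For $t\le0$, let $\xi_j(t)=(-\infty,2j+t]$. For $t\ge0$, let $\xi_0(t+1)=\Phi\xi_0(t)$ and
$$\xi_j(t+1)=\Phi\xi_j(t)\cup(-\infty,R_{j-1}(t)+3]\qquad(j\ge1).$$
A joint induction on $t$ shows that, for all $t\in\mathbb Z$,
$$\xi_j(t)\supset(-\infty,R_{j-1}(t)+2]\quad(j\ge1),\qquad R_j(t+1)\le R_j(t)+1\quad(j\ge0).\tag{8}$$
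So (S1) and (S2) hold, and (S3) is vacuous.

*Every lattice path from the origin with $j$ defects ends in $\xi_j$.* We check this one step at a time.

* An upward open step preserves membership in $\xi_j$.
* An upward defect from $\xi_{j-1}(t)$ ends at a position at most $R_{j-1}(t)+1$, which lies in $\xi_j(t+1)$.
* A downward step from $\xi_{j-1}(t)$ ends at a position at most $R_{j-1}(t)+1\le R_{j-1}(t-1)+2$. By (8), this lies in $\xi_j(t-1)$.

### The inner system

Call $\kappa'$ *admissible* if $\kappa'=2$, or if $0<\kappa'<2$ and $\mathbb P(1<\tau\le1+\kappa')>0$. The infimum of the admissible values is $\kappa$. Condition (A) says that $\kappa$ itself is admissible.

Fix an admissible $\kappa'$. Let $\xi_j(0)=(-\infty,0]$, let $\xi_0(t+1)=\Phi\xi_0(t)$, and for $j\ge1$ let
$$\xi_j(t+1)=\Phi\xi_j(t)\cup\xi_{j-1}(t+1)\cup J .$$
With $y=R_{j-1}(t)$, the set $J$ is empty except in the following cases.

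* If $\kappa'<2$ and the edge from $(y,t)$ to $(y+1,t+1)$ has weight in $(1,1+\kappa']$, then $J=\{y+1\}$.
* If $\kappa'=2$ and the path $(y,t),(y+1,t+1),(y+2,t),(y+3,t+1)$ is open, then $J=\{y+3\}$. This is the bypass used in [M, AD].

Property (S1) is clear, and (S2) follows by induction on $j$. Given $\mathcal F_t$, the set $J$ is nonempty with a fixed positive probability. When $R_j(t)=y$, its element lies strictly to the right of $\Phi\xi_j(t)$. So (S3) holds.

By induction, each site of $\xi_j(t)$ is reached from $(-\infty,0]\times\{0\}$ by a path within levels $[0,t]$ of total excess at most $\kappa'j$.

### The sandwich

For $x=(z,t)$, let $K^{\rm out}(x)$ and $K^{\rm in}(x)$ denote $\inf\{j:R_j(t)\ge z\}$ in the two systems.

**Lemma 9.** There are identically distributed variables $W(x)\ge0$, with all moments finite, such that w.o.p., for all $x=(z,t)\in\Lambda$ with $\ell^2\le t\le n$ and $0\le z\le n$,
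$$\kappa K^{\rm out}(x)-W(0)-W(x)\ \le\ \tilde T(0,x)-t\ \le\ \kappa'K^{\rm in}(x)+W(0)+W(x).$$

*Proof.* On the level of $x$, let $u(x)$ be the nearest percolating site weakly to the right of $x$. Let $v(x)$ be the nearest site weakly to the left of $x$ that has an infinite downward open path. With $|\cdot|$ denoting graph distance, put
$$W(x)=3|\tilde x-x|+T(\tilde x,u(x))+T(\tilde x,v(x)).$$

The sites $\tilde x,u(x),v(x)$ lie in the infinite open cluster, and their distances from $x$ have exponential tails. By the Antal–Pisztora estimates [AP], with probability at least $1-Ce^{-cm}$ any two cluster sites within distance $m$ of $x$ are joined by an open path of length at most $Cm$. So $W(x)$ has all moments.

*Lower bound.* A path from $\tilde0$ to $\tilde x$ extends to a path from $0$ to $x$ by adding $a=|\tilde0|+|\tilde x-x|$ steps. The original path therefore has at least $K^{\rm out}(x)-a$ defects, and it gains at least $t-a$ levels. Its weight is at least $t+\kappa K^{\rm out}(x)-3a$.

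*Upper bound.* Assume $K^{\rm in}(x)<\infty$, and write $u=u(0)$ and $v=v(x)$. W.o.p. their positions satisfy $u\le2\ell$ and $v\ge-2\ell$.

Let $\Gamma$ be an upward open path from $u$ to its leftmost descendant on level $t$. Apply the mirror images of (P2) and (P4), with a union bound over $u\in[0,2\ell]$. This shows that w.o.p. $\Gamma$ ends at a position at most $2\ell-\alpha t/2<v$.

Let $\Gamma'$ be an upward open path from level $0$ to $v$. If $\Gamma$ and $\Gamma'$ meet, then $T(u,v)=t$. Otherwise $\Gamma$ is strictly to the left of $\Gamma'$ on every level in $[0,t]$.

In the latter case, the inner system supplies a path $\pi$ in this strip with excess at most $\kappa'K^{\rm in}(x)$. It starts weakly to the left of $\Gamma$ and ends weakly to the right of $\Gamma'$. Its horizontal displacement from either path is even and changes by at most $2$ per step. So $\pi$ meets $\Gamma$ and afterwards meets $\Gamma'$.

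Follow $\Gamma$, then $\pi$, then $\Gamma'$. Since all excesses are nonnegative, $T(u,v)\le t+\kappa'K^{\rm in}(x)$. The triangle inequality completes the proof. ∎

## 5. Proofs of the main theorems

Below, $K$ stands for either $K^{\rm out}$ or $K^{\rm in}$. Under (A) we take $\kappa'=\kappa$. By [AP] and the triangle inequality, $\|\tilde T(0,x)\|_q\le C_q|x|$ for every $q\ge1$.

### Proof of Theorem 1

The event $\{K(x_n)\le j\}$ equals $\{R_j(n)-\alpha n\ge2\sigma\sqrt{nk}\}$. By Theorem 4, w.o.p. for all $j\le2k$,
$$\frac{R_j(n)-\alpha n}{\sigma\sqrt n}=\frac{\mathcal B_j(n)}{\sqrt n}+O\Big(\frac{k\ell^{17}}{\sqrt n}\Big).\tag{9}$$
The error is $o(k^{-1/6})$ because $k\le n^{3/7-\varepsilon}$.

Fix $y\in\mathbb R$ and take $j=\lfloor k+yk^{1/3}\rfloor$. Then $2\sqrt{j+1}-2\sqrt k=(y+o(1))k^{-1/6}$, so
$$\mathbb P(K(x_n)\le j)\to\mathbb P(\chi\ge-y).$$
Thus $(k-K(x_n))/k^{1/3}\Rightarrow\chi$ for both systems.

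Let $X_n$ be the normalized variable in the theorem. Since the $W(x)$ are tight and $k\to\infty$, Lemma 9 gives $X_n\Rightarrow\chi$. If $\tau<\infty$ a.s., then
$$|T(0,x)-\tilde T(0,x)|\le T(0,\tilde0)+T(x,\tilde x)$$
is tight, which gives the statement for $T$.

Now suppose $k\ge n^\varepsilon$. By (1), (9) and Lemma 9, for all $q$ and $D$,
$$\mathbb P(|X_n|>y)\le C_qy^{-q}+O(n^{-D})\qquad(1\le y\le k^{1/3}).$$
In particular, $|X_n|\le k^{1/3}$ w.o.p. The moments of $X_n$ are polynomially bounded, so the event $|X_n|>k^{1/3}$ contributes $o(1)$ to each of them. Every moment of $X_n$ is therefore bounded in $n$, and so all moments converge. ∎

### Proof of Theorem 3

Take $n=\lceil s^{-8}\rceil$ and $x=((\alpha+s)n+O(1),n)\in\Lambda$. Put $k=s^2n/(4\sigma^2)$, which is of order $n^{3/4}$. By Theorem 4 and (1), w.o.p.,
$$R_j(n)=\alpha n+2\sigma\sqrt{nj}+O(k\ell^{17})\qquad(k/2\le j\le2k).$$
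Hence $K(x)=k(1+O(s\ell^{17}))$ w.o.p.

For each admissible $\kappa'$, Lemma 9 and the moment bound on $\tilde T$ give
$$\mu(x)\le\mathbb E\tilde T(0,x)\le n+\kappa'k\big(1+O(s\ell^{17})\big).$$

If $\kappa=0$, the trivial lower bound $\mu(x)\ge n$ suffices. Otherwise, let $T'$ and $\mu'$ correspond to the weights $\min(\tau,1+\kappa)$. These weights have the same open edges. So $\mu\ge\mu'$, and $T'(0,x)\ge n+\kappa K^{\rm out}(x)$.

For bounded positive weights, Alexander [A, Theorem 3.2] proved that $\mathbb ET'(0,x)\le\mu'(x)+C|x|^{1/2}\log|x|$. Therefore
$$\mu(x)\ge n+\kappa k\big(1-O(s\ell^{17})\big)-C\sqrt n\log n .$$

Divide both bounds by $n$. We have $\mu(x)/n=\mu(\alpha+s,1)+O(1/n)$, $n^{-1/2}\le s^4$, and $\ell^{17}=O(\log^{34}(1/s))$. Under (A), taking $\kappa'=\kappa$ gives the stated error. In general, let $s\downarrow0$ and then take the infimum over admissible $\kappa'$. ∎

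### Proof of Theorem 2

**One source.** We first show that $\mathcal L_n(\mathbf a;\cdot)\Rightarrow\mathcal L(\mathbf a;\cdot)$ locally uniformly, for each fixed $\mathbf a\in\mathbb R^2$. By translation invariance we may take $\mathbf a=(0,0)$, allowing $O(1)$ rounding errors in the other endpoint.

Let $(y,t)$ range over a compact subset of $\{t>0\}$, and write $(z,m)=\Pi(y,t)$. Apply Theorem 4 and Lemma 9 with a large multiple of $n$ in place of $n$.

Consider integers $j=kt-uk^{1/3}$ with $|u|\le k^{1/6}$. Put $t'=j/k$ and $y'=y+uk^{-1/3}/2$. Then $(y',t')-(y,t)\to0$ uniformly, and
$$t'+2y'k^{-1/3}=t+2yk^{-1/3},$$
$$2t'\sqrt k+2y'k^{1/6}=2t\sqrt k+2yk^{1/6}-uk^{-1/6}.$$
Theorem 4, Brownian scaling, and (2) at $(y',t')$ now give, in a suitable coupling,
$$\frac{k^{1/6}\,(R_j(m)-z)}{\sigma\sqrt n}=\mathcal L(0,0;y,t)-u+o(1).$$
The error tends to zero in probability, uniformly in $y,t,u$. Since $R_j(m)$ is nondecreasing in $j$,
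$$\frac{kt-K(\Pi(y,t))}{k^{1/3}}\Rightarrow\mathcal L(0,0;y,t)\quad\text{locally uniformly.}\tag{10}$$

Call the left side $F_n^{\rm out}$ or $F_n^{\rm in}$, according to the system. Since $k\ge n^\varepsilon$, w.o.p. $W\le k^{1/6}$ at all the polynomially many sites involved. So Lemma 9 gives, uniformly,
$$F_n^{\rm in}-o(1)\le\mathcal L_n(0,0;\cdot)\le F_n^{\rm out}+o(1).$$

Any joint subsequential limit of $(F^{\rm in}_n,F^{\rm out}_n)$ consists of two ordered continuous functions with the same law. They must be equal. This proves the one-source convergence. It also shows that
$$\mathcal L_n(0,0;\cdot)-F_n^{\rm out}\to0\quad\text{in probability, locally uniformly.}\tag{11}$$
By the lattice symmetry $x\mapsto-x$, each $\mathcal L_n(\cdot;\mathbf a)$ also converges in law, locally uniformly, to a continuous function.

**Finite-dimensional distributions.** We use the characterization of Dauvergne–Zhang [DZ, Theorem 1.1]. A random function $\mathcal M$ on $\{(x,s;y,t)\in\mathbb Q^4:s<t\}$ extends to a directed landscape if:

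1. it satisfies the reverse triangle inequality;
2. its increments $\mathcal M(\cdot,s_i;\cdot,s_{i+1})$ are independent for rational $s_1<s_2<\cdots$;
3. for each rational $\mathbf a$, the function $\mathcal M(\mathbf a;\cdot)$ has the law of $\mathcal L(\mathbf a;\cdot)$.

Let $\mathcal M$ be a subsequential limit of $\mathcal L_n$ on rational points. Property 3 was just proved. Property 1 holds exactly for $\mathcal L_n$, because the centering is additive and $\tilde T$ satisfies the triangle inequality.

For property 2, note that $K^{\rm out}$ depends only on the layers between its two endpoints. Fix a small rational $\delta>0$. For bounded spatial coordinates and large $n$, the time intervals $[s_i,s_{i+1}-\delta]$ use disjoint layers. By (11), the increments $\mathcal M(\cdot,s_i;\cdot,s_{i+1}-\delta)$ are independent. Now let $\delta\downarrow0$, using the continuity supplied by property 3. Hence $\mathcal M$ has the law of $\mathcal L$.

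**Uniform convergence.** By the two preceding parts and Skorokhod's representation theorem, we may assume the following holds almost surely. For every $\mathbf a\in\mathbb Q^2$, the functions $\mathcal L_n(\mathbf a;\cdot)$ and $\mathcal L_n(\cdot;\mathbf a)$ converge locally uniformly to the corresponding sections of a single landscape $\mathcal L$.

Let $(\mathbf a;\mathbf b)$ range over a compact subset of $\{s<t\}$, and let $\delta$ be small and rational. Choose $\mathbf a^-,\mathbf a^+\in\delta\mathbb Z^2$ within spatial distance $\delta$ of $\mathbf a$. Take them respectively earlier and later than $\mathbf a$, by a time in $[\delta,2\delta]$. Then
$$\mathcal L_n(\mathbf a;\mathbf a^+)+\mathcal L_n(\mathbf a^+;\mathbf b)\ \le\ \mathcal L_n(\mathbf a;\mathbf b)\ \le\ \mathcal L_n(\mathbf a^-;\mathbf b)-\mathcal L_n(\mathbf a^-;\mathbf a).$$
Only finitely many points $\mathbf a^\pm$ occur. So both bounds converge uniformly to the same expressions with $\mathcal L$ in place of $\mathcal L_n$.

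By [DOV, Corollary 10.7], on bounded sets
$$\Big|\mathcal L(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\le C'(t-s)^{1/4}$$
for an almost surely finite random $C'$. Hence $\mathcal L(\mathbf a;\mathbf a^+)$ and $\mathcal L(\mathbf a^-;\mathbf a)$ tend to $0$ uniformly as $\delta\downarrow0$. By continuity of $\mathcal L$, both bounds tend uniformly to $\mathcal L(\mathbf a;\mathbf b)$. ∎

## References

- [A] K. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, *Ann. Probab.* 25 (1997).
- [AB] S. Armstrong, A. Bou-Rabee, Fluctuation bounds for rotationally invariant first-passage percolation, arXiv:2610.42124.
- [AD] A. Auffinger, M. Damron, Differentiability at the edge of the percolation cone and related results in first-passage percolation, arXiv:1105.4172.
- [AP] P. Antal, A. Pisztora, On the chemical distance for supercritical Bernoulli percolation, *Ann. Probab.* 24 (1996).
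- [Ba] Y. Baryshnikov, GUEs and queues, *Probab. Theory Related Fields* 119 (2001).
- [BaS] E. Bashtova, A. Shashkin, Strong Gaussian approximation for cumulative processes, arXiv:2006.09583.
- [BEGG] A.-L. Basdevant, N. Enriquez, L. Gerin, J.-B. Gouéré, The shape of large balls in highly supercritical percolation, arXiv:1305.0104.
- [BKS] I. Benjamini, G. Kalai, O. Schramm, First passage percolation has sublinear distance variance, *Ann. Probab.* 31 (2003).
- [BM] T. Bodineau, J. Martin, A universality property for last-passage percolation paths close to the axis, *Electron. Commun. Probab.* 10 (2005).
- [BS] J. Baik, T. Suidan, A GUE central limit theorem and universality of directed first and last passage site percolation, *IMRN* (2005).
- [BSS] R. Basu, V. Sidoravicius, A. Sly, Rotationally invariant first passage percolation: breaking the $n/\log n$ variance barrier, arXiv:2604.01214.
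- [CT] R. Cerf, M. Théret, Weak shape theorem for first passage percolation with infinite passage times, *Ann. Inst. H. Poincaré Probab. Stat.* 52 (2016).
- [D] R. Durrett, Oriented percolation in two dimensions, *Ann. Probab.* 12 (1984).
- [DL] R. Durrett, T. Liggett, The shape of the limit set in Richardson's growth model, *Ann. Probab.* 9 (1981).
- [DOV] D. Dauvergne, J. Ortmann, B. Virág, The directed landscape, *Acta Math.* 229 (2022).
- [DZ] D. Dauvergne, L. Zhang, Characterization of the directed landscape from the KPZ fixed point, arXiv:2412.13032.
- [GP] A. Galves, E. Presutti, Edge fluctuations for the one dimensional supercritical contact process, *Ann. Probab.* 15 (1987).
- [GRSZ] P. Groisman, A. Ramírez, S. Saglietti, S. Zaninovich, A universality property for large deviations of RWRE close to the axis, arXiv:2601.19024.
- [K] T. Kuczek, The central limit theorem for the right edge of supercritical oriented percolation, *Ann. Probab.* 17 (1989).
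- [LR] M. Ledoux, B. Rider, Small deviations for beta ensembles, *Electron. J. Probab.* 15 (2010).
- [M] R. Marchand, Strict inequalities for the time constant in first passage percolation, *Ann. Appl. Probab.* 12 (2002).
- [MZ] S. McKeown, X. Zhang, Near-the-axis universality in last passage percolation, arXiv:2509.25059.
- [NP] C. Newman, M. Piza, Divergence of shape fluctuations in two dimensions, *Ann. Probab.* 23 (1995).
- [RVV] J. Ransford, B. Vető, B. Virág, The dynamical Seppäläinen–Johansson model and the Brownian web landscape, arXiv:2611.16599.
- [SS] A. Sarkar, R. Sun, Brownian web in the scaling limit of supercritical oriented percolation in dimension 1+1, arXiv:1108.1258.
- [TW] C. Tracy, H. Widom, Level-spacing distributions and the Airy kernel, *Comm. Math. Phys.* 159 (1994).
- [VV] B. Vető, B. Virág, The geometry of coalescing random walks, the Brownian web distance and KPZ universality, arXiv:2305.15246.
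- [Z] Y. Zhang, Shape curvatures and transversal fluctuations in the first passage percolation model, arXiv:math/0701689.
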